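\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calI}{\mathcal I}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calU}{\mathcal U}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dlog}{dlog}
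\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Curves over finite fields all of whose lifts are Hodge generic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Jacobian of a curve over $\overline{\F}_p$ has complex multiplication, and one may ask whether the curve has a lift to characteristic zero that keeps at least one non-trivial endomorphism. We show that for every prime $p$ and every $g\ge 7$ the answer is negative for a positive proportion of curves of genus $g$, and for almost all of them if $g\ge 27$. Every lift of these curves, however ramified, is Hodge generic. For $g\le 6$ the same class of curves does lift with real multiplication. We also show that no lift of a general curve lies on a special subvariety of $\calA_g$ of codimension at least $13g$, as the Zilber--Pink conjecture predicts.
\end{abstract}

\maketitle

\section{Introduction}

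Let $g\ge 3$ be an integer, $p$ a prime, $k=\overline{\F}_p$ and $W=W(k)$. Write $\calM_g$ and $\calA_g$ for the moduli spaces of curves and of principally polarised abelian varieties. A \emph{lift} of a smooth projective curve $C$ over $k$ is a smooth projective curve $\calC$ with special fibre $C$ over the ring of integers of a finite extension $K$ of $W[1/p]$. We write $\End(\calC)$ for the endomorphism ring of the Jacobian of $\calC_{\overline K}$. We call $\calC$ \emph{Hodge generic} if this Jacobian has Mumford--Tate group $\GSp_{2g}$, which forces $\End(\calC)=\Z$. By Tate~\cite{Tate}, the Jacobian of $C$ itself always has complex multiplication (CM). It is therefore natural to ask whether every curve over $k$ has a lift with $\End(\calC)\ne\Z$.

For abelian varieties, Oort~\cite{Oort} showed that a CM lift need not exist; see also \cite{CCO,KLSS}. An ordinary abelian variety does have one, its canonical lift, and Katz~\cite{Katz} asked whether the canonical lift of a Jacobian is a Jacobian. Oort and Sekiguchi~\cite{OS} gave counterexamples. Dwork and Ogus~\cite{DO} showed that for odd $p$ and $g\ge4$ this fails for the general curve, already modulo $p^2$. By the Andr\'e--Oort conjecture for $\calA_g$, proved by Tsimerman~\cite{Ts}, CM Jacobians are not Zariski dense in $\calM_g$ for $g\ge4$, so a general curve over $k$ has no CM lift at all.

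These results leave open whether part of the endomorphism ring can be lifted. The main case is real multiplication by an order in the totally real subfield of the CM field. The conductor of this order is unbounded, so infinitely many Hilbert modular varieties must be considered at once, and the lift may be arbitrarily ramified. Hilbert modular varieties have codimension $g(g-1)/2$ in $\calA_g$, which exceeds $\dim\calM_g=3g-3$ exactly when $g\ge7$. The Zilber--Pink conjecture~\cite{Pink} predicts that the curves lying on special subvarieties of codimension greater than $3g-3$ are not Zariski dense in $\calM_g$. Their reductions should then be non-dense modulo every prime.

That conjecture is open. Maulik and Poonen~\cite{MP} showed that jumping loci of Picard numbers and endomorphism rings are $p$-adically nowhere dense, but this does not produce a residue disc that avoids them. Reductions of unlikely intersections in abelian varieties are studied by Dogra--Pandit~\cite{DP} and Dogra--Saha~\cite{DS}; see \cite{UY} for recent work on special loci in $\calM_g$.

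\medskip

In this paper we answer the lifting question in every characteristic. We work on the space $\calI_g$ of ordinary stable curves with a basis of logarithmic differentials. This space is irreducible, and at its totally degenerate points the quadrics containing the canonical curve can be written down over $\F_p$. From these points we obtain a dense open subset $\calU$ of the ordinary locus of $\calM_g\otimes k$ (Definition~\ref{def:U}) over which we control all lifts.

\begin{introtheorem}[Theorem~\ref{thm:special}]\label{thm:A}
Let $C\in\calU(k)$. Then no lift of $C$ lies on a special subvariety of $\calA_g$ of codimension at least $13g$. If $g\ge52$, every lift $\calC$ of $C$ with geometrically simple Jacobian has $\End(\calC)=\Z$.
\end{introtheorem}

We say that an ordinary curve over a finite field is \emph{of Weyl type} if the characteristic polynomial of Frobenius on its Jacobian $J$ has Galois group $(\Z/2)^g\rtimes S_g$. We say that it is \emph{split} if the \'etale Tate module $T_pJ(k)$ has a $\Z_p$-basis of eigenvectors for Frobenius. For such curves the answer changes exactly at genus seven.

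\begin{introtheorem}[Theorem~\ref{thm:dichotomy}]\label{thm:B}
Let $C$ be a split curve of Weyl type lying in $\calU$. If $g\le6$, then $C_k$ has a lift over $W$ whose Jacobian has real multiplication by an order in a field of degree $g$. If $g\ge7$, then every lift of $C_k$ is Hodge generic.
\end{introtheorem}

Combining these theorems with the equidistribution of Frobenius elements gives:

\begin{introtheorem}\label{thm:C}
For every prime $p$ and every $g\ge7$ there are curves of genus $g$ over $\overline{\F}_p$ all of whose lifts are Hodge generic, and so have endomorphism ring $\Z$. As $m\to\infty$, their proportion in $\calM_g(\F_{p^m})$ is bounded below by a positive constant, and it tends to $1$ if $g\ge27$.
\end{introtheorem}

In particular, a curve over a number field is Hodge generic as soon as it reduces to one of these curves at a single place.

\medskip

\noindent The paper is organised as follows. In Section~2 we introduce $\calI_g$ and study which spaces of quadrics with coefficients in $\F_p$ span the quadratic differentials. In Section~3 we apply this to Serre--Tate parameters and prove Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}.

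\section{The moduli space $\calI_g$}

\subsection{Set-up and geometry of $\calI_g$}\

A stable curve $C$ over $k$ is \emph{ordinary} if Frobenius is bijective on $H^1(C,\calO_C)$. Then $H^1(C,\F_p)\otimes k=H^1(C,\calO_C)$, so Serre duality makes the dual $V(C)$ of $H^1(C,\F_p)$ an $\F_p$-structure on $H^0(C,\omega_C)$. If $C$ is smooth with Jacobian $J$, then $V(C)$ is the space of logarithmic differentials, and $V(C)=T/pT$ for $T=T_pJ(k)$. The spaces $V(C)$ form a local system on the ordinary locus of $\overline{\calM}_g\otimes k$.

\begin{definition}
Put $V:=\F_p^g$. Let $\calI_g$ be the moduli stack over $k$ of ordinary stable curves $C$ of genus $g$ with an isomorphism $V\simeq V(C)$. Let $\calI_g^\circ$ be the open substack where $C$ is smooth. For $x\in\calI_g(k)$ with underlying curve $C$, multiplication of differentials gives a map
\[ \rho_x:\Sym^2V\otimes k\longrightarrow H^0(C,\omega_C^{2}). \]
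\end{definition}

\begin{lemma}\label{lem:irr}
The stack $\calI_g$ is irreducible.
\end{lemma}

\begin{proof}
It is finite \'etale over the ordinary locus of $\overline{\calM}_g\otimes k$, so it is smooth and $\calI_g^\circ$ is dense. The geometric monodromy group of $T$ on the ordinary locus of $\calM_g$ is $\GL_g(\Z_p)$, by Ekedahl~\cite{Ek}; see also \cite[\S4]{AP}. Hence $\calI_g^\circ$ is connected.
\end{proof}

\begin{definition}
An $\F_p$-subspace $L\subseteq\Sym^2V$ is \emph{spanning} if $\rho_x$ is surjective on $L\otimes k$ for some $x\in\calI_g(k)$. A non-zero $L$ is \emph{strongly spanning} if every hyperplane of $L$ is spanning.
\end{definition}

The maps $\rho_x$ are the fibres of a map of vector bundles. By Lemma~\ref{lem:irr}, if $\rho_x$ is surjective (resp.\ injective) on $L\otimes k$ at one point, then it is so on a dense open substack.

We test these conditions on graph curves in the sense of Bayer--Eisenbud~\cite{BE}. Over $\mathbb C$, residues on stable curves were used to study real multiplication by Bainbridge--M\"oller~\cite{BM}. We view $\Sym^2V$ as the space of quadratic forms on $U:=V^\vee$, and write $B_Q(u,u')=Q(u+u')-Q(u)-Q(u')$.

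\begin{lemma}\label{lem:graph}
Let $w_1,\dots,w_g$ be a basis of $U$, with dual basis $z_1,\dots,z_g$ of $V$. There is a point $x\in\calI_g(k)$ at which $\rho_x$ is surjective with kernel $I_w\otimes k$, where
\[ I_w:=\langle z_iz_j: j-i\ge3\rangle_{\F_p}. \]
\end{lemma}

\begin{proof}
Start from a triangle with vertices $0,1,2$ on the sphere. For $j=3,\dots,g$, insert a vertex $j$ into a face with vertices $j-3,j-2,j-1$ and join it to them. This gives a triangulation whose $3g-3$ edges are the pairs $\{i,j\}$ with $1\le j-i\le3$. Its dual graph $\Gamma$ is trivalent of genus $g$. Let $C$ be the stable curve with rational components and dual graph $\Gamma$.

The curve $C$ is ordinary, and taking residues identifies $V(C)$ with $H_1(\Gamma,\F_p)$. The latter is the space of tuples $(a_0,\dots,a_g)\in\F_p^{g+1}$ modulo constants, and the residue at the node dual to $\{i,j\}$ is $\pm(a_j-a_i)$. Identify $V$ with $V(C)$ so that $w_j$ is the functional $a_j-a_{j-1}$. Up to sign, the residue functionals at the nodes are then
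\[ w_j,\qquad w_j+w_{j-1},\qquad w_j+w_{j-1}+w_{j-2}. \]

A quadratic differential on $\mathbb P^1$ with at most three simple poles is zero. So a section of $\omega_C^2$ is determined by its leading coefficients at the nodes, and these give $H^0(C,\omega_C^2)\simeq k^{3g-3}$. The leading coefficient of $\rho_x(Q)$ at a node with residue functional $u$ is $Q(u)$. These $3g-3$ functionals of $Q$ span the same space as
\begin{equation}\label{eq:band}
Q(w_j),\qquad B_Q(w_j,w_{j-1}),\qquad B_Q(w_j,w_{j-2}),
\end{equation}
which are the coefficients of the monomials $z_iz_j$ with $|i-j|\le2$.
\end{proof}

Thus $L$ is spanning as soon as $L+I_w=\Sym^2V$ for some basis $w$. Equivalently, it suffices that the functionals \eqref{eq:band} are linearly independent on $L$.

\subsection{Spanning subspaces}\

For a subspace $E\subseteq\Sym^2V$ and $u\in U$, let $r_E(u)$ be the rank of the map $E\to V$, $Q\mapsto B_Q(u,\cdot)$. The \emph{density} of a subset of $U$ is its cardinality divided by $p^g$.

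\begin{lemma}\label{lem:rank}
Suppose that $\dim E>10g$.
\begin{enumerate}
\item The vectors $u$ with $r_E(u)\le9$ span a subspace $U_E$ of codimension at least $20$.
\item The set of common zeros of $E$ in $U$ has density at most $(p^{-10}+p^{-20})^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $c$ be the codimension of $U_E$. Choose a basis of $U_E$ consisting of vectors with $r_E\le9$, and extend it to a basis of $U$. The forms $Q\in E$ with $B_Q(U_E,U)=0$ make up a subspace of codimension at most $9(g-c)$. Such a form is determined by its values on the $g$ basis vectors and by the values of $B_Q$ on pairs of distinct basis vectors outside $U_E$. Hence
\[ 10g<9(g-c)+g+c(c-1)/2, \]
which gives $c\ge20$.

(2) Let $\psi$ be a non-trivial additive character of $\F_p$. The density $\delta$ of common zeros is the average of $\psi(Q(u))$ over $(Q,u)\in E\times U$. For fixed $Q$, expanding the square shows that $|p^{-g}\sum_u\psi(Q(u))|^2$ is at most the density of $\{u:B_Q(u,\cdot)=0\}$. By the Cauchy--Schwarz inequality and (1),
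\[ \delta^2\le p^{-g}\sum_{u\in U}p^{-r_E(u)}\le p^{-10}+p^{-20}.\qedhere \]
\end{proof}

\begin{lemma}\label{lem:large}
Every subspace $L\subseteq\Sym^2V$ of dimension at least $13g-5$ is spanning.
\end{lemma}

\begin{proof}
We choose the basis $w$ one vector at a time. Given $w_1,\dots,w_j$, let $L_j\subseteq L$ be the common kernel of those functionals \eqref{eq:band} that involve only these vectors. Put $\Pi_j:=\langle w_{j-1},w_j\rangle$, omitting vectors of non-positive index. Every $Q\in L_j$ vanishes on $\Pi_j$. We maintain the following conditions, which are empty for $j=0$:
\begin{enumerate}
\item[(a)] $w_1,\dots,w_j$ are independent, and the functionals defining $L_j$ are independent on $L$;
\item[(b)] $r_{L_j}(w_j)\ge7$, and $r_{L_j}(y)\ge4$ for all non-zero $y\in\Pi_j$.
\end{enumerate}
Let $j<g$ and $E:=L_j$. Then $\dim E\ge13g-5-(3g-6)>10g$, so Lemma~\ref{lem:rank} applies. Consider the sets of $u\in U$ for which, respectively,
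\begin{enumerate}
\item[(i)] $u\in\langle w_1,\dots,w_j\rangle$;
\item[(ii)] there is a non-zero $y\in\Pi_j$ with $B_Q(u,y)=0$ for all $Q\in E$;
\item[(iii)] there is a $y\in\Pi_j$ with $Q(u+y)=0$ for all $Q\in E$;
\item[(iv)] $u\in U_E+\Pi_j$.
\end{enumerate}
By (b) and Lemma~\ref{lem:rank}, their densities add up to at most
\[ p^{-1}+(p+1)p^{-4}+p^2(p^{-10}+p^{-20})^{1/2}+p^{-18}. \]
This expression decreases with $p$ and is less than $0.82$ for $p=2$. Choose $w_{j+1}=u$ outside all four sets.

The new functionals are $Q(u)$ and $B_Q(u,y)$, with $y$ running through the given basis of $\Pi_j$. For $Q\in E$ and $y\in\Pi_j$ we have $Q(u+y)=Q(u)+B_Q(u,y)$. A linear relation among the new functionals on $E$ would therefore put $u$ in (ii) or (iii). Since $u$ is not in (i) either, (a) holds for $j+1$.

As $u$ is not in (iv), we have $r_E(u+y)\ge10$ for all $y\in\Pi_j$. Passing from $L_j$ to $L_{j+1}$ lowers each rank by at most $3$. So $r_{L_{j+1}}(u+y)\ge7$ and $r_{L_{j+1}}(w_j)\ge4$, which gives (b) for $j+1$. For $j=g$, condition (a) and Lemma~\ref{lem:graph} prove the claim.
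\end{proof}

For real multiplication we need an exact result on one particular subspace. For a basis $e=(e_1,\dots,e_g)$ of $V$, put
\[ D_e:=\langle e_ie_j:i<j\rangle_{\F_p}\subseteq\Sym^2V. \]

\begin{lemma}\label{lem:D}
If $g\le6$, then $\rho_x$ is injective on $D_e\otimes k$ for some $x$. If $g\ge7$, then $D_e$ is strongly spanning.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_g$ be the basis of $U$ dual to $e$. Then $D_e$ is the kernel of the surjection
\[ \mathrm{ev}:\Sym^2V\to\F_p^g,\qquad Q\mapsto(Q(v_1),\dots,Q(v_g)). \]
For $g=3$ we have $I_w=0$, and there is nothing to prove. For $g=4$ and $g=5$, define a basis $w$ by
\[ v=(w_1+w_4,\,w_1,\,w_2,\,w_3),\quad\text{resp.}\quad v=(w_1+w_4,\,w_1+w_5,\,w_2+w_5,\,w_1,\,w_3). \]
In both cases $\mathrm{ev}$ is injective on $I_w$, so $D_e\cap I_w=0$ and Lemma~\ref{lem:graph} applies.

For $g\ge6$, define $w$ by
\begin{gather*}
v_1=w_1+w_4,\qquad v_2=w_1+w_3+w_5,\qquad v_3=w_1+w_6,\\
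v_4=w_2+w_5,\qquad v_5=w_2+w_6,\qquad v_6=w_3+w_6,\qquad v_j=w_1+w_j\quad(j\ge7).
\end{gather*}
This substitution is invertible over $\Z$. Indeed $w_6=v_3+v_4-v_5+v_6-v_2$, and the other $w_i$ are then found in turn. For $Q=\sum_{j-i\ge3}c_{ij}z_iz_j\in I_w$ we have
\[ \mathrm{ev}(Q)=(c_{14},c_{15},c_{16},c_{25},c_{26},c_{36},c_{17},\dots,c_{1g}). \]
For $g=6$ these are all the coefficients of $Q$, so again $D_e\cap I_w=0$.

Now let $g\ge7$. The formula shows that $\mathrm{ev}$ is surjective on $I_w$, so $D_e+I_w=\Sym^2V$. The vector $w_4$ occurs only in $v_1$, and $w_7$ only in $v_7$. Hence $z_4=e_1$ and $z_7=e_7$, and so $e_1e_7\in I_w$. A hyperplane $H$ of $D_e$ omits some monomial $e_ie_j$, and after reordering $e$ we may assume that it omits $e_1e_7$. Then $H+I_w=D_e+I_w=\Sym^2V$, so $H$ is spanning.
\end{proof}

The next proposition collects what will be used in Section~3.

\begin{proposition}\label{prop:span}
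Let $e$ be any basis of $V$.
\begin{itemize}
\item[(i)] Every subspace of $\Sym^2V$ of dimension at least $13g$ is strongly spanning.
\item[(ii)] If $g\ge7$, then $D_e$ is strongly spanning.
\item[(iii)] If $g\le6$, then $\rho_x$ is injective on $D_e\otimes k$ for all $x$ in a dense open substack of $\calI_g$.
\end{itemize}
\end{proposition}

\section{Lifts and endomorphisms}

Let $x\in\calI_g^\circ(k)$ have underlying curve $C$ and Jacobian $J$. Put $T:=T_pJ(k)$ and $S:=\Sym^2T$. The module $S$ is free of rank $N:=g(g+1)/2$, and we write $s\mapsto\bar s$ for the map $S\to S/pS=\Sym^2V$. Let $R$ be the universal deformation ring of $C$. It is a power series ring over $W$ in $d:=3g-3$ variables, and a lift of $C$ is a local $W$-homomorphism $y:R\to\calO_K$.

The Serre--Tate pairing of the universal Jacobian is a $\Z_p$-linear map $S\to1+\mathfrak m_R$, $s\mapsto q_s$. We use the following facts.
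\begin{itemize}
\item[(ST1)] An endomorphism $\beta$ of $J$ fixed by the Rosati involution extends to the Jacobian of the lift $y$ if and only if $y(q_{\beta(t)t'})=y(q_{t\beta(t')})$ for all $t,t'\in T$ \cite[Theorem~2.1]{Katz}.
\item[(ST2)] The Kodaira--Spencer isomorphism for $\calA_g$ identifies $\bar s$ with $\dlog q_s$ modulo $p$ \cite[Theorem~3.7.1]{Katz}, and the codifferential of the Torelli map is $\rho_x$ \cite{OSt}.
\item[(ST3)] Dividing by the canonical subgroup defines a lift $\Phi$ of the absolute Frobenius on the ordinary locus of $\calA_g$ over $W/p^2$. It is semilinear for the Frobenius $\sigma$ of $W$, and $\Phi^*q_s=q_s^p$ \cite[\S4.1]{Katz}.
\end{itemize}
By (ST2), if $\rho_x(\bar s_1),\dots,\rho_x(\bar s_n)$ are linearly independent, then $q_{s_1}-1,\dots,q_{s_n}-1$ are part of a system of coordinates of $R$ over $W$.

\begin{definition}
For a lift $\calC$ corresponding to $y$, put
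\[ \Rel(\calC):=\{s\in S: y(q_s)\text{ is a root of unity}\}. \]
This is a saturated submodule of $S$. Its image $\overline{\Rel}(\calC)\subseteq\Sym^2V$ therefore has dimension $\rank\Rel(\calC)$.
\end{definition}

Let $A$ be the Jacobian of $\calC_K$, and let $G$ be its Mumford--Tate group for an arbitrary embedding $\overline K\to\mathbb C$. Suppose that $A$ descends to a finitely generated field $K_0\subseteq K$. By Deligne~\cite{Del}, for every prime $\ell$ an open subgroup of $\Gal(\overline K_0/K_0)$ acts on $T_\ell A$ through $G(\Q_\ell)$. The next lemma is a form of a theorem of Noot~\cite{Noot}.

\begin{lemma}\label{lem:noot}
If $\calC$ lies on a special subvariety of $\calA_g$ of codimension $c$, then $\rank\Rel(\calC)\ge c$.
\end{lemma}

\begin{proof}
There is an extension $0\to T^\vee(1)\to T_pA\to T\to0$ whose class is the Kummer class of the Serre--Tate pairing. So the absolute Galois group of $K_\infty:=K(\mu_{p^\infty})$ acts through a unipotent group $\Lambda\subseteq\Hom(S,\Z_p(1))$. An element $s\in S$ annihilates $\Lambda$ exactly when the Kummer class of $y(q_s)$ vanishes over $K_\infty$. The group $H^1(K_\infty/K,\Z_p(1))$ is finite, and $1+\mathfrak m_K$ injects into $H^1(K,\Z_p(1))$. Hence the annihilator of $\Lambda$ is $\Rel(\calC)$, and $\Lambda$ has rank $N-\rank\Rel(\calC)$.

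By Deligne's theorem, $\Lambda\otimes\Q_p$ lies in the Lie algebra of $G_{\Q_p}$. Its elements map $T_pA\otimes\Q_p$ into $T^\vee(1)\otimes\Q_p$ and kill this subspace. Over the completion of $\overline K$, this subspace gives the Hodge--Tate filtration. That filtration is defined by a cocharacter of $G$ conjugate to the Hodge cocharacter \cite[\S2.3]{CS}. The rank of $\Lambda$ is therefore at most the dimension of the $(-1,1)$-part of the Lie algebra of $G$. This is the dimension of the smallest special subvariety through $A$, so it is at most $N-c$.
\end{proof}

We now show that lifts of a general curve have few relations. As in the work of Raynaud~\cite{Ray} and Buium~\cite{Bui} on torsion points, we first dispose of ramification and then work modulo $p^2$.

\begin{lemma}\label{lem:unram}
Let $L\subseteq\Sym^2V$ be non-zero, and suppose that $\rho_x$ is surjective on $H\otimes k$ for every hyperplane $H$ of $L$. Let $\calC$ be a lift, corresponding to $y$, with $L\subseteq\overline{\Rel}(\calC)$. Let $\widetilde L\subseteq\Rel(\calC)$ be the submodule generated by lifts of a basis of $L$. Then $y(R)=W$, and there is a linear map $\varepsilon:L\to\F_p$ such that
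\[ y(q_s)\equiv1+p\,\varepsilon(\bar s)\pmod{p^2}\qquad\text{for all }s\in\widetilde L. \]
\end{lemma}

\begin{proof}
The homomorphism $s\mapsto y(q_s)$ maps $\widetilde L$ onto $\mu_{p^n}$ for some $n\ge0$. If $n=0$, choose $s_1,\dots,s_d\in\widetilde L$ such that the $\rho_x(\bar s_i)$ form a basis. The $q_{s_i}-1$ are coordinates of $R$ and are killed by $y$. So $y(R)=W$, and we take $\varepsilon=0$.

If $n\ge1$, the elements $s\in\widetilde L$ with $y(q_s)\in\mu_{p^{n-1}}$ map onto a hyperplane of $L$. We may therefore choose $s_1,\dots,s_d$ among them, which gives $y(R)\subseteq W[\mu_{p^{n-1}}]$. But $y(R)$ contains $\mu_{p^n}$. This is possible only for $p=2$ and $n=1$. In that case $y(R)=W$ and $y(q_s)=\pm1$, and the claim follows from $-1\equiv1+2\pmod4$.
\end{proof}

The proof of the next proposition adapts the method of Dwork--Ogus~\cite{DO}, in which an obstruction modulo $p^2$ is shown to be non-zero by differentiating it.

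\begin{proposition}\label{prop:key}
Let $L\subseteq\Sym^2V$ be strongly spanning. There is a dense open substack $\calI_L\subseteq\calI_g^\circ$ such that $L\not\subseteq\overline{\Rel}(\calC)$ for every lift $\calC$ of every $x\in\calI_L(k)$.
\end{proposition}

\begin{proof}
Choose a non-empty connected affine scheme $Y_0$, \'etale over $\calI_g^\circ$, on which the curve has a level-$\ell$ structure for a prime $\ell\ge3$, $\ell\ne p$. By (ST2), each $a\in\Sym^2V$ gives a section of the pullback of $\Omega^1_{\calA_g}$ to $Y_0$. Its image $\omega_a\in\Omega^1(Y_0)$ has value $\rho_x(a)$ at $x$. By Lemma~\ref{lem:irr} we may shrink $Y_0$ so that the hypothesis of Lemma~\ref{lem:unram} holds at every point. We may also assume that $\omega_{a_1},\dots,\omega_{a_d}$ is a basis of $\Omega^1_{Y_0}$ for some $a_1,\dots,a_d\in L$.

Let $Y$ be the lift of $Y_0$ that is \'etale over $\calM_g\otimes W/p^2$, and let $\tau$ be the Torelli map on $Y$, with level structure. The completed local ring of $Y$ at $x$ is $R/p^2$. Let $\varphi$ be a $\sigma$-linear lift to $Y$ of the absolute Frobenius. The maps $\tau\circ\varphi$ and $\Phi\circ\tau$ agree modulo $p$, so they differ by a $p$-linear map $\tau^*\Omega^1_{\calA_g}\to\calO_{Y_0}$. Let $h_a\in\calO(Y_0)$ be its value on $a\in\Sym^2V$. By (ST2) and (ST3), at every $x\in Y_0(k)$ we have
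\begin{equation}\label{eq:frob}
\varphi^*q_s=q_s^p\,(1+p\,h_{\bar s})\qquad\text{in }R/p^2.
\end{equation}

The lifts $\varphi$ form a torsor under the $p$-linear maps $\theta:\Omega^1_{Y_0}\to\calO_{Y_0}$, and changing $\varphi$ by $\theta$ adds $\theta(\omega_a)$ to $h_a$. So for each linear map $\varepsilon:L\to\F_p$ we may choose $\varphi$ with $h_{a_i}=\varepsilon(a_i)$ for $i=1,\dots,d$. With this choice, define the closed subset
\[ Z_\varepsilon:=\{x\in Y_0: h_a(x)=\varepsilon(a)\text{ for all }a\in L\}. \]

Suppose that $x\in Y_0(k)$ has a lift $y$ with $L\subseteq\overline{\Rel}(\calC)$. Take $\widetilde L$ and $\varepsilon$ as in Lemma~\ref{lem:unram}, and reduce $y$ to a map $R/p^2\to W/p^2$. For $s\in\widetilde L$, Equation~\eqref{eq:frob} gives
\[ y(\varphi^*q_s)=1+p\,h_{\bar s}(x),\qquad\text{while}\qquad\sigma(y(q_s))=1+p\,\varepsilon(\bar s). \]
Choose $s_i\in\widetilde L$ lifting $a_i$. The $\sigma$-linear maps $y\circ\varphi^*$ and $\sigma\circ y$ agree on the coordinates $q_{s_i}-1$, so they are equal. Hence $x\in Z_\varepsilon$.

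Next we show that $Z_\varepsilon\ne Y_0$. Otherwise $h_a$ is constant for every $a\in L$. Consider the $p$-linear endomorphism $\zeta:=p^{-1}\varphi^*$ of $\Omega^1_{Y_0}$. Applying $\dlog$ to \eqref{eq:frob} gives
\[ \zeta(\omega_a)=\omega_a+dh_a=\omega_a\qquad(a\in L). \]
Write $\omega_a=\sum_if_i(a)\,\omega_{a_i}$ with $f_i(a)\in\calO(Y_0)$. Applying $\zeta$ shows that $f_i(a)^p=f_i(a)$, so $f_i(a)\in\F_p$. Then $\ker f_1$ is a hyperplane of $L$ whose image does not span $\Omega^1_{Y_0}$, contrary to the choice of $Y_0$.

There are finitely many $\varepsilon$, so we may take for $\calI_L$ the image of $Y_0\setminus\bigcup_\varepsilon Z_\varepsilon$.
\end{proof}

\begin{definition}\label{def:U}
Let $\calI'$ be the intersection of the substacks $\calI_L$ for all strongly spanning $L$ and, if $g\le6$, of the substacks in Proposition~\ref{prop:span}(iii) for all $e$. Put $\calI'':=\calI'\cap\calI_g^\circ$. Let $\calU\subseteq\calM_g\otimes k$ be the locus of ordinary curves all of whose preimages in $\calI_g^\circ$ lie in $\calI''$.
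\end{definition}

The intersection is finite, and $\calI_g^\circ$ is irreducible and finite over the ordinary locus. So $\calU$ is open and dense. By Proposition~\ref{prop:key}, if $\calC$ is a lift of a curve in $\calU$, then $\overline{\Rel}(\calC)$ contains no strongly spanning subspace.

\begin{theorem}\label{thm:special}
Let $\calC$ be a lift of a curve in $\calU(k)$. Then $\rank\Rel(\calC)<13g$, and $\calC$ lies on no special subvariety of codimension at least $13g$. If $g\ge52$ and the Jacobian of $\calC_{\overline K}$ is simple, then $\End(\calC)=\Z$.
\end{theorem}

\begin{proof}
The first two claims follow from Proposition~\ref{prop:span}(i) and Lemma~\ref{lem:noot}. Suppose that the Jacobian is simple and $\End(\calC)\ne\Z$.

If some element of $\End(\calC)\setminus\Z$ is fixed by the Rosati involution, it generates a totally real field of degree $n\ge2$. Then $\calC$ lies on a special subvariety of dimension $g(g/n+1)/2\le g(g+2)/4$. Otherwise there is a non-zero skew element. It generates an imaginary quadratic field, and $\calC$ lies on a special subvariety of dimension at most $g^2/4$. In both cases the codimension is at least $g^2/4$, which is at least $13g$ for $g\ge52$.
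\end{proof}

We turn to curves of Weyl type. The second half of the following proof is Serre's argument with Frobenius tori.

\begin{lemma}\label{lem:weyl}
Let $C$ be a curve of Weyl type over $\F_{p^m}$, with Frobenius endomorphism $\pi$, and let $\calC$ be a lift of $C_k$. Then either $\calC$ is Hodge generic, or $\End(\calC)$ contains $n(\pi+\bar\pi)$ for some integer $n\ge1$.
\end{lemma}

\begin{proof}
Let $\alpha_1,\bar\alpha_1,\dots,\alpha_g,\bar\alpha_g$ be the eigenvalues of $\pi$. The multiplicative relations among the $\alpha_i/\bar\alpha_i$ span a subspace of $\Q^g$ that is stable under signed permutations, so it is $0$ or $\Q^g$. Since $C$ is ordinary, $\alpha_i/\bar\alpha_i$ is not a root of unity. Hence the subspace is $0$, and the eigenvalues generate a group of rank $g+1$.

In particular, every positive power of $\pi$ has $2g$ distinct eigenvalues, and $\End(J_k)\otimes\Q=\Q(\pi)$ by \cite{Tate}. The only non-trivial block system for the Galois group on the eigenvalues consists of the pairs $\{\alpha_i,\bar\alpha_i\}$. So the subfields of $\Q(\pi)$ are $\Q$, $\Q(\pi+\bar\pi)$ and $\Q(\pi)$. As $\End(\calC)\otimes\Q$ is one of them, it remains to show that $\End(\calC)=\Z$ implies $G=\GSp_{2g}$.

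The Jacobian of $\calC$ descends to an abelian scheme over a finitely generated normal subring of $\calO_K$. The image of this subring in $k$ is a finite field, over which we obtain a model of $J_k$. By Deligne's theorem, a power of $\pi$ lies in $G(\Q_\ell)$ for $\ell\ne p$. Hence the connected reductive group $G$ has rank $g+1$. Since $\End(\calC)=\Z$, it acts absolutely irreducibly. By Borel--de Siebenthal~\cite{BdS}, a proper connected reductive subgroup of maximal rank in $\GSp_{2g}$ acts reducibly over an algebraic closure. Thus $G=\GSp_{2g}$.
\end{proof}

\begin{theorem}\label{thm:dichotomy}
Let $C$ be a split curve of Weyl type lying in $\calU$. If $g\le6$, then $C_k$ has a lift $\calC$ over $W$ with $\pi+\bar\pi\in\End(\calC)$. If $g\ge7$, then every lift of $C_k$ is Hodge generic.
\end{theorem}

\begin{proof}
Let $t_1,\dots,t_g$ be a basis of $T$ consisting of eigenvectors for $\pi$, and let $e$ be its reduction modulo $p$. The endomorphism $\beta:=\pi+\bar\pi$ is fixed by the Rosati involution and generates a totally real field of degree $g$. We have $\beta t_i=b_it_i$, where $b_1,\dots,b_g\in\Z_p$ are the $g$ distinct conjugates of $\beta$. By (ST1), the endomorphism $n\beta$ extends to the lift $y$ if and only if
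\begin{equation}\label{eq:RM}
y(q_{t_it_j})^{n(b_i-b_j)}=1\qquad\text{for all }i<j.
\end{equation}

Let $g\le6$. By the definition of $\calU$, the map $\rho_x$ is injective on $D_e\otimes k$. So the elements $q_{t_it_j}-1$ with $i<j$ are part of a system of coordinates of $R$. Sending all coordinates to zero gives a lift over $W$ that satisfies \eqref{eq:RM} with $n=1$.

Let $g\ge7$, and suppose that a lift $\calC$ is not Hodge generic. By Lemma~\ref{lem:weyl}, after enlarging $K$, Equation~\eqref{eq:RM} holds for some $n\ge1$. Then $t_it_j\in\Rel(\calC)$ for all $i<j$, so $D_e\subseteq\overline{\Rel}(\calC)$. This is impossible, because $D_e$ is strongly spanning by Proposition~\ref{prop:span}(ii).
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:C}.}
Let $M$ be the dense open subscheme of $\calM_g\otimes\F_p$ parametrising ordinary curves without automorphisms. By the Lang--Weil estimates, the proportion of $\calM_g(\F_{p^m})$ lying in both $M$ and $\calU$ tends to $1$. The proportion of curves of Weyl type also tends to $1$, by Chavdarov~\cite{Chav} and Kowalski~\cite{Kow}; see \cite[Introduction, Application~(iv)]{AP} for this statement.

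Let $g\ge27$, and let $C$ be a curve of Weyl type in $\calU$. By Lemma~\ref{lem:weyl}, a lift that is not Hodge generic has real multiplication by a field of degree $g$. It then lies on a special subvariety of codimension $g(g-1)/2\ge13g$, which Theorem~\ref{thm:special} excludes. This proves the last assertion.

For general $g\ge7$, by Theorem~\ref{thm:dichotomy} it suffices to bound the proportion of split curves from below. Fix a diagonal matrix $\gamma\in\GL_g(\Z_p)$ with distinct entries. For $n$ large, Hensel's lemma shows that every matrix congruent to $\gamma$ modulo $p^n$ has $g$ eigenvectors close to the standard basis vectors. These eigenvectors form a $\Z_p$-basis. The geometric monodromy group of $T/p^nT$ on $M$ is $\GL_g(\Z/p^n)$, as recalled in the proof of Lemma~\ref{lem:irr}. By the Chebotarev density theorem, the proportion of $M(\F_{p^m})$ with Frobenius conjugate to $\gamma$ modulo $p^n$ tends to a positive limit. All these curves are split. \qed

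\begin{remark}
The Zilber--Pink conjecture suggests that $13g$ in Theorem~\ref{thm:A} can be replaced by $3g-2$. By Proposition~\ref{prop:key}, this would follow if every subspace of $\Sym^2V$ of dimension $3g-3$ were spanning. The proportion in Theorem~\ref{thm:C} would then tend to $1$ for all $g\ge7$. We do not know whether this maximal rank property holds, and for $7\le g\le26$ we obtain only a positive proportion. Our results say nothing about the residue discs outside $\calU$, so they do not imply the Zilber--Pink conjecture for $\calM_g$ in characteristic zero.
\end{remark}

\end{document}
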